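\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Non-hyperbolic spacelike cocompact groups]{Non-hyperbolic spacelike cocompact groups in pseudo-Riemannian hyperbolic geometry}
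\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $p\geq 3$ and $q\geq 1$, we construct Zariski-dense discrete subgroups of $\SO(p,q+1)$ which act cocompactly on a complete spacelike $p$-submanifold of $\HH^{p,q}$ and are not Gromov hyperbolic. The largest rank of a free abelian subgroup can be any integer between $2$ and $\min(p-1,q+1)$. We also obtain examples containing products of surface groups or of free groups. This gives higher Teichm\"uller spaces, of arbitrarily large dimension, which contain Zariski-dense representations and no Anosov representation. It also gives Cauchy compact anti-de Sitter spacetimes with Zariski-dense, non-hyperbolic holonomy group in every dimension at least four.
\end{abstract}

\maketitle

\section{Introduction}

The study of discrete groups acting on spacelike submanifolds goes back to Mess \cite{mes}, who classified the globally hyperbolic anti-de Sitter $3$-manifolds with a closed Cauchy surface of genus at least two. Their holonomies form a whole connected component of the space of representations of a surface group into $\SO_0(2,2)$. Barbot--M\'erigot \cite{bm} and Barbot \cite{bar} extended this picture to deformations of uniform lattices of $\SO(p,1)$ inside $\SO(p,2)$.

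The natural setting for these results is the pseudo-Riemannian hyperbolic space
$$\HH^{p,q}=\{x\in\RR^{p,q+1} \mid \ip{x}{x}=-1\},$$
where the form has $p$ positive and $q+1$ negative directions. (This is a double cover of the usual projective model.) For $q=1$ it is anti-de Sitter space. A submanifold is \emph{spacelike} if the metric induced on it is Riemannian.

\begin{definition}
A discrete subgroup of $\OO(p,q+1)$ is \emph{spacelike cocompact} if it acts properly discontinuously and cocompactly on a connected, complete, spacelike $p$-dimensional submanifold of $\HH^{p,q}$.
\end{definition}

Using the solution of the asymptotic Plateau problem by Seppi--Smith--Toulisse \cite{sst}, Beyrer--Kassel \cite{bk} showed that such groups give connected components of representation spaces consisting entirely of discrete and faithful representations (Fact~\ref{fact:bk}). These components are called \emph{higher Teichm\"uller spaces}. Their theorem does not require the group to be Gromov hyperbolic.

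There are two classical families of spacelike cocompact groups. The first consists of uniform lattices of $\SO(p,1)$ and their deformations. These groups are Gromov hyperbolic and can be Zariski-dense \cite{bk}. The second consists of the \emph{split} examples, namely products of uniform lattices in
$$\SO(d_1,1)\times\dots\times\SO(d_k,1)\subset\SO(p,k),\qquad d_1+\dots+d_k=p,\quad k\geq 2 .$$
These are not Gromov hyperbolic, but they are reducible.

Barbot--M\'erigot conjectured that for $q=1$ no other groups occur \cite[Conj.\,8.11]{bm}. Lee--Marquis \cite{lm} disproved this for $4\leq p\leq 8$, using Coxeter polytopes. Monclair--Schlenker--Tholozan \cite{mst} gave counterexamples in all higher dimensions, using Gromov--Thurston manifolds. The groups of \cite{mst} are again Gromov hyperbolic, and the known examples coming from Coxeter polytopes are confined to low dimension. The non-hyperbolic half of the problem is the following.

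\begin{question}\label{q:main}
Given $p$ and $q$, is there a Zariski-dense spacelike cocompact subgroup of $\SO(p,q+1)$ which is not Gromov hyperbolic? How large can its abelian subgroups be?
\end{question}

To our knowledge, no such group was known in high dimension. The analogous existence problem for divisible convex sets was solved by Benoist \cite{ben} in low dimension and by Blayac--Viaggi \cite{bv} in every dimension.

\subsection{Free abelian subgroups and products}

Our main result answers Question~\ref{q:main}.

\begin{theorem}\label{thm:abelian}
Let $p\geq 3$ and $q\geq 1$, and let $1\leq k\leq\min(p-1,q+1)$. There is a torsion-free, Zariski-dense, spacelike cocompact subgroup $\Gamma$ of $\SO(p,q+1)$ which contains an $\RR$-diagonalizable subgroup isomorphic to $\ZZ^k$, and no subgroup isomorphic to $\ZZ^{k+1}$.
\end{theorem}

\begin{remark}
The range of $k$ is optimal. A discrete $\RR$-diagonalizable subgroup has rank at most the real rank of $\SO(p,q+1)$, hence at most $q+1$. A complete spacelike $p$-submanifold is diffeomorphic to $\RR^p$, so a subgroup $\ZZ^p$ of a spacelike cocompact group has finite index, which rules out Zariski density. For $p=2$, a spacelike cocompact group is virtually a surface group, so it is Gromov hyperbolic or virtually abelian. Thus, for $p\geq 2$ and $q\geq 1$, the first part of Question~\ref{q:main} has a positive answer exactly when $p\geq 3$.
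\end{remark}

We can also prescribe nonabelian products. Below, a \emph{surface group} is the fundamental group of some closed hyperbolic surface.

\begin{theorem}\label{thm:products}
Let $p\geq 3$ and $q\geq 1$. There is a torsion-free, Zariski-dense, spacelike cocompact subgroup of $\SO(p,q+1)$ which contains
\begin{enumerate}
\item\label{it:surf} the direct product of $s$ surface groups and of $\ZZ^j$, whenever $s\leq 3$, $p>2s+j$ and $q\geq s+j-1$;
\item\label{it:free} the direct product of $k$ nonabelian free groups, whenever $p\geq 2k+1$ and $q\geq 2k-1$.
\end{enumerate}
\end{theorem}

\subsection{Applications: higher Teichm\"uller spaces and anti-de Sitter spacetimes}

Only Gromov hyperbolic groups admit Anosov representations. Theorem~\ref{thm:abelian} therefore produces higher Teichm\"uller spaces of a non-Anosov kind.

\begin{corollary}\label{cor:teich}
For any $p\geq 3$, $q\geq 1$ and $N\geq 1$, there exist a closed aspherical $p$-manifold $M$ and a connected component $\mathcal T$ of $\Hom(\pi_1(M),\PO(p,q+1))$ such that
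\begin{itemize}
\item every representation in $\mathcal T$ is discrete and faithful, and none is Anosov;
\item $\mathcal T$ contains a continuous $N$-parameter family of pairwise nonconjugate Zariski-dense representations.
\end{itemize}
\end{corollary}

For $q=1$, the quotient of the invariant hypersurface is a Cauchy hypersurface of a globally hyperbolic spacetime (see \cite{mes,bm}). Theorems \ref{thm:abelian} and~\ref{thm:products} then read as follows.

\begin{corollary}\label{cor:ads}
For every $p\geq 3$, there is a globally hyperbolic, Cauchy compact anti-de Sitter spacetime of dimension $p+1$ whose holonomy group is Zariski-dense in $\SO(p,2)$ and contains $\ZZ^2$. The group may be chosen to contain the product of a surface group with $\ZZ$ if $p\geq 4$, and the product of two surface groups if $p\geq 5$.
\end{corollary}

\subsection{A general theorem on tilted reflections}

All of these results come from one statement. Fix an orthogonal decomposition
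$$V:=\RR^{p,q+1}=W\oplus E,$$
where $W$ has signature $(p,1)$ and $E$ is negative definite. Let $\HH^p$ be one sheet of $W\cap\HH^{p,q}$.

Let $K\neq\QQ$ be a totally real number field, viewed inside $\RR$. We suppose that $W=W_K\otimes_K\RR$, where $W_K$ is a quadratic space over $K$ which is positive definite at all the other real places. We then say that $W_K$ is \emph{admissible}. Such a space has no nonzero isotropic vector.

\begin{definition}\label{def:tilted}
A \emph{tilted system} is a nonempty finite family of vectors $n_a=\nu_a+\tau_a$, for $a\in A$, with $\nu_a\in W_K$ and $\tau_a\in E$, such that
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} $\ip{n_a}{n_a}>0$ for all $a$;
\item\label{T2} for all $a\neq b$, either $\ip{n_a}{n_b}=0$ or $\ip{\nu_a}{\nu_b}^2>\ip{\nu_a}{\nu_a}\ip{\nu_b}{\nu_b}$;
\item\label{T3} for each $a$ there is $x_a\in\HH^p$ with $\ip{x_a}{\nu_a}=0$ and $\ip{x_a}{\nu_b}<0$ for all $b\neq a$.
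\end{enumerate}
The system is \emph{open} if there is a future-pointing isotropic vector $\xi\in W$ with $\ip{\xi}{\nu_a}<0$ for all $a$.
\end{definition}

In other words, the hyperplanes $H_a:=\HH^p\cap\nu_a^\perp$ bound a polyhedron of $\HH^p$, and any two of them are either ultraparallel or become orthogonal once their normals are tilted into $V$. Openness means that the polyhedron contains a neighborhood of an ideal point.

We write $r_a\in\OO(V)$ for the reflection in $n_a^\perp$. We write $\kappa$ for the largest number of pairwise orthogonal vectors $n_a$.

\begin{theorem}\label{thm:general}
Let $p\geq 3$ and $q\geq 1$, and let $(n_a)_{a\in A}$ be an open tilted system. Then the $r_a$ generate the right-angled Coxeter group in which two generators commute exactly when their vectors are orthogonal. Moreover, there is a torsion-free, Zariski-dense, spacelike cocompact subgroup $\Gamma$ of $\SO(p,q+1)$ which contains a finite-index subgroup of this Coxeter group, and no subgroup isomorphic to $\ZZ^{\kappa+1}$.
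\end{theorem}

Here is the idea of the proof. We project the hyperplanes $H_a$ to a closed arithmetic hyperbolic manifold in which they meet only at the prescribed angles, and we cut along them. The resulting pieces have corners, with angles that need not be submultiples of $\pi$, so we cannot reflect them inside $\HH^p$. We reflect in the tilted normals instead. Each reflection still fixes the corresponding face pointwise, and adjacent reflections now commute. Changing an angle $\alpha$ to $\pi-\alpha$ does not affect this, so we need no control on which side of a hypersurface a piece lies. The reflected copies form a manifold which is locally a spacelike graph, and a covering argument shows that it is globally one.

The congruence argument we use to control intersections goes back to Millson \cite{mil} (see also \cite{jm,bhw}). The gluing is the basic construction of reflection group theory \cite{vin,dav}, and the covering argument is modeled on one of Mess \cite{mes}. Reflection groups in $\HH^{p,q}$ were used earlier in \cite{dgk,lm}, and piecewise totally geodesic spacelike hypersurfaces in \cite{mst}. For a single hypersurface, tilting is a form of bending \cite{jm}. The new point is that it can be done simultaneously along hypersurfaces crossing at non-right angles, in any dimension.

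\subsection{Organization of the paper}

Section~\ref{sec:remind} recalls two results on spacelike submanifolds. In Section~\ref{sec:walls} we build a hyperbolic polyhedron from a tilted system, and in Section~\ref{sec:graph} we reflect it into a spacelike graph. Theorem~\ref{thm:general} and its addendum on deformations are proved in Section~\ref{sec:proof}. In Section~\ref{sec:applic} we exhibit tilted systems and deduce Theorems \ref{thm:abelian} and~\ref{thm:products} and Corollary~\ref{cor:teich}.

\section{Reminders on spacelike graphs}\label{sec:remind}

Write points of $V$ as $(y,t)\in\RR^p\times\RR^{q+1}$, with quadratic form $|y|^2-|t|^2$, and set $\pi(y,t):=y$.

An \emph{admissible sphere} is the set of rays through the vectors $(u,\theta(u))$, for $u\in\Sph^{p-1}$, where $\theta:\Sph^{p-1}\to\Sph^q$ is $1$-Lipschitz and no two of the rays are opposite. Any two of these vectors have nonpositive scalar product. If the sphere spans $V$, then its image in $\mathbb P(V)$ is a non-degenerate non-positive $(p-1)$-sphere in the terminology of \cite{bk}.

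\begin{fact}[\cite{sst}]\label{fact:sst}
Every admissible sphere is the ideal boundary of a unique complete maximal spacelike $p$-submanifold of $\HH^{p,q}$. This submanifold is diffeomorphic to $\RR^p$.
\end{fact}

\begin{fact}[\cite{bk}]\label{fact:bk}
Let $p\geq 2$ and $q\geq1$. Let $\Gamma$ be a finitely generated group of virtual cohomological dimension $p$, with no infinite nilpotent normal subgroup. The injective and discrete representations of $\Gamma$ into $\PO(p,q+1)$ which preserve a non-degenerate non-positive $(p-1)$-sphere form a union of connected components of $\Hom(\Gamma,\PO(p,q+1))$.
\end{fact}

The submanifolds we construct are only piecewise smooth. The next lemma shows that this is enough.

\begin{lemma}\label{lem:smooth}
Let $\Sigma\subset\HH^{p,q}$ be a subset such that $\pi:\Sigma\to\RR^p$ is a homeomorphism. Suppose that each point of $\Sigma$ has a neighborhood in $\Sigma$ on which $\ip{x}{x'}\leq-1$. Let $\Gamma$ be a torsion-free, Zariski-dense, discrete subgroup of $\SO(p,q+1)$ acting properly discontinuously and cocompactly on $\Sigma$. Then $\Gamma$ preserves an admissible sphere spanning $V$, and is spacelike cocompact.
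\end{lemma}

\begin{proof}
For $x=(y,t)\in\Sigma$ we have $|t|^2=1+|y|^2$. Set $u:=(y,1)/|t|$ and $\theta:=t/|t|\in\Sph^q$. Then $u$ ranges over an open hemisphere of $\Sph^p$, and $\theta$ is a function of $u$. For two points of $\Sigma$,
$$\ip{x}{x'}+1=|t|\,|t'|\,(u\cdot u'-\theta\cdot\theta').$$
Thus $\theta$ is locally $1$-Lipschitz. Since the hemisphere is convex, $\theta$ is $1$-Lipschitz and extends to the equator $\Sph^{p-1}$.

The rays through $(u,\theta(u))$, for $u\in\Sph^{p-1}$, are the accumulation rays of $\Sigma$ at infinity. They form a $\Gamma$-invariant set, which spans $V$ by Zariski density. If two of them were opposite, then by nonpositivity they would be orthogonal to all the others, hence to $V$, which is impossible. So they form an admissible sphere.

The maximal submanifold $\Sigma'$ of Fact~\ref{fact:sst} is $\Gamma$-invariant by uniqueness. The stabilizer in $\OO(V)$ of a point of $\HH^{p,q}$ together with a spacelike tangent $p$-plane is compact, so $\Gamma$ acts properly discontinuously, hence freely, on $\Sigma'$. The $p$-manifold $\Gamma\backslash\Sigma'$ is homotopy equivalent to the closed $p$-manifold $\Gamma\backslash\Sigma$. It therefore has nonzero homology in degree $p$ with $\ZZ/2\ZZ$ coefficients, and so it is closed.
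\end{proof}

\section{Walls in congruence covers}\label{sec:walls}

In this section and the next, we fix a tilted system $(n_a)_{a\in A}$. We shall use the following observation several times. Since $E$ is negative definite,
\begin{equation}\label{eq:gram}
\big(\ip{\nu_a}{\nu_b}\big)_{a,b}-\big(\ip{n_a}{n_b}\big)_{a,b}\quad\text{is positive semidefinite.}
\end{equation}
In particular, each $\nu_a$ is spacelike. If some of the $n_a$ are pairwise orthogonal, then the corresponding $\nu_a$ have a positive definite Gram matrix. The two cases in \ref{T2} are thus mutually exclusive.

\subsection{The arrangement of walls}

Let $\mathcal O$ be the ring of integers of $K$. Choose an $\mathcal O$-lattice $L\subset W_K$ with $\ip{L}{L}\subset\mathcal O$. After multiplying the $n_a$ by a positive integer, we may assume that $\nu_a\in L$ for all $a$.

For an integer $m\geq3$, let $\Lambda=\Lambda(m)$ be the group of elements of $\SO_0(W)$ which preserve $L$ and act trivially on $L/mL$. It is a torsion-free uniform lattice of $\SO_0(W)$, by \cite{bhc}. We let it act trivially on $E$.

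A \emph{wall} is a hyperplane $\gamma H_a$ with $\gamma\in\Lambda$ and $a\in A$. By \ref{T3}, there is a point $o\in\HH^p$ with $\ip{o}{\nu_a}<0$ for all $a$. Fix a closed ball $B\subset\HH^p$ whose interior contains $o$ and all the $x_a$.

\begin{lemma}\label{lem:congruence}
The family of walls is locally finite. If $m$ is large enough, then the following hold for all $\gamma,\gamma'\in\Lambda$ and $a,b\in A$.
\begin{enumerate}
\item\label{it:ball} If $\gamma H_a$ meets $B$, then $\gamma\nu_a=\nu_a$.
\item\label{it:meet} If $\gamma H_a$ meets $\gamma'H_b$, then either $a=b$ and $\gamma\nu_a=\gamma'\nu_a$, or $a\neq b$ and
$$\ip{n_a}{n_b}=\ip{\gamma n_a}{\gamma'n_b}=0.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the vectors of $L$ which have the same norm as $\nu_a$ and are orthogonal to some point of a given compact subset of $\HH^p$. They form a bounded subset of $W$. They are also bounded at the other real places, where the form is definite. So there are finitely many of them, which proves local finiteness. Take the compact set to be $B$. For large $m$, the only such vector in $\nu_a+mL$ is $\nu_a$, which proves \eqref{it:ball}.

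Suppose $x\in\gamma H_a\cap\gamma'H_b$, and set
$$\delta:=\ip{\gamma\nu_a}{\gamma'\nu_b}-\ip{\nu_a}{\nu_b}\in m\mathcal O.$$
The vectors $\gamma\nu_a$ and $\gamma'\nu_b$ lie in the positive definite space $W\cap x^\perp$. By the Cauchy--Schwarz inequality, applied in this space and at the other real places, all the conjugates of $\delta$ are bounded independently of $m$. A nonzero element of $m\mathcal O$ has a conjugate of absolute value at least $m$. Hence $\delta=0$ for large $m$.

If $a=b$, then $\gamma\nu_a-\gamma'\nu_a$ is a vector of norm zero in $W\cap x^\perp$, so it vanishes. If $a\neq b$, then the Cauchy--Schwarz inequality excludes the second case of \ref{T2}, so $\ip{n_a}{n_b}=0$. As $\Lambda$ acts trivially on $E$, we get $\ip{\gamma n_a}{\gamma'n_b}=\ip{n_a}{n_b}+\delta=0$.
\end{proof}

Fix such an $m$. In the second case of Lemma~\ref{lem:congruence}.\eqref{it:meet}, the vectors $\gamma\nu_a$ and $\gamma'\nu_b$ are linearly independent by \eqref{eq:gram}, so the two walls are distinct. Consequently, each wall $H=\gamma H_a$ has a well-defined \emph{type} $a$, \emph{normal} $\nu_H:=\gamma\nu_a$ and \emph{tilted normal} $n_H:=\gamma n_a$. We record that
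\begin{equation}\label{eq:tilt}
\ip{v}{n_H}=\ip{v}{\nu_H}\qquad\text{for all }v\in W.
\end{equation}
The walls through a given point have distinct types, pairwise orthogonal tilted normals, and linearly independent normals.

\subsection{The chamber}

Let $D$ be the closure of the component of the complement of the walls which contains $o$. It is a convex polyhedron, in general with infinitely many facets.

Let $\Lambda_D$ be the stabilizer of $D$ in $\Lambda$. It acts cocompactly on $D$, because $\Lambda$ is cocompact and the walls are locally finite.

Let $\mathcal F$ be the set of facets of $D$. For $F\in\mathcal F$, we write $\nu_F$ and $n_F$ for the normal and the tilted normal of the wall containing $F$. Near each of its points, $D$ is an orthant for the walls through that point. By Lemma~\ref{lem:congruence}.\eqref{it:ball} and \ref{T3}, each $H_a$ contains a facet $F_a$ of $D$.

\section{From the chamber to a spacelike graph}\label{sec:graph}

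\subsection{The reflected manifold}

Let $R$ be the right-angled Coxeter group with generators $s_F$, for $F\in\mathcal F$, in which $s_F$ and $s_{F'}$ commute when $F\cap F'\neq\varnothing$. The group $\Lambda_D$ permutes the generators, and we set
$$\widehat\Gamma:=R\rtimes\Lambda_D.$$

For $x\in D$, let $R_x$ be the finite subgroup generated by the $s_F$ with $x\in F$. Define
$$\U:=(R\times D)/\!\sim,\qquad (r,x)\sim(r',x)\iff r^{-1}r'\in R_x .$$
Since $D$ is locally an orthant, $\U$ is a connected topological $p$-manifold. The group $\widehat\Gamma$ acts on it faithfully, properly discontinuously and cocompactly. The hyperbolic metric on the copies of $D$ defines an invariant length metric $d$ on $\U$, which is complete by cocompactness.

Let $\rho(s_F)$ be the reflection of $V$ in $n_F^\perp$, and let $\rho(\lambda):=\lambda$ for $\lambda\in\Lambda_D$. By Lemma~\ref{lem:congruence}.\eqref{it:meet}, this defines a representation $\rho:\widehat\Gamma\to\OO(V)$. By \eqref{eq:tilt}, the reflection $\rho(s_F)$ fixes $F$ pointwise. We therefore have a continuous $\rho$-equivariant map
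$$f:\U\longrightarrow\HH^{p,q},\qquad f([r,x]):=\rho(r)x .$$

\subsection{Local structure}

\begin{lemma}\label{lem:local}
There is $c>0$ such that every point of $\U$ has a neighborhood on which
\begin{equation}\label{eq:local}
\ip{f(z)-f(z')}{f(z)-f(z')}\geq c\,d(z,z')^2 .
\end{equation}
\end{lemma}

\begin{proof}
By equivariance and cocompactness, it is enough to work near a point $[1,x]$, with a constant depending on $x$.

Let $S$ be the set of facets containing $x$, and let $T\subset W\cap x^\perp$ be the subspace orthogonal to all $\nu_F$ with $F\in S$. The tangent cone of $D$ at $x$ has the form
$$C=T\oplus\sum_{F\in S}\RR_{\geq0}\,e_F,$$
where $e_F\in W\cap x^\perp$ is orthogonal to $T$ and to $\nu_{F'}$ for $F'\in S\smallsetminus\{F\}$, but not to $\nu_F$. By \eqref{eq:tilt}, the same orthogonality relations hold with tilted normals in place of normals. It follows that
$$\Pi:=T\oplus\bigoplus_{F\in S}\RR\,n_F$$
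is an orthogonal direct sum, contained in $x^\perp$. It is positive definite of dimension $p$, so its orthogonal complement $\Pi'$ in $x^\perp$ is negative definite.

The orthogonal projection $x^\perp\to\Pi$ is the identity on $T$, and sends each $e_F$ to a nonzero multiple of $n_F$. Thus it maps $C$ isomorphically onto an orthant of $\Pi$. It also commutes with $\rho(R_x)$, which acts on $\Pi$ by changing the signs of the $n_F$. Hence it identifies $(R_x\times C)/\!\sim$ with $\Pi$, and the set $\rho(R_x)\,C$ is the graph of a continuous map $\phi:\Pi\to\Pi'$ which is linear on each orthant.

Give $\Pi$ and $\Pi'$ their Euclidean norms. Each cone $\rho(r)C$ spans a positive definite subspace, so each linear piece of $\phi$ has norm less than $1$. Therefore $\phi$ is $\ell$-Lipschitz for some $\ell<1$.

A neighborhood of $[1,x]$ is now parametrized by a small ball around $0$ in $\Pi$. The parametrization $w\mapsto z(w)$ is Lipschitz, and
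$$f(z(w))=h(w)\,x+w+\phi(w),\qquad h(w):=\sqrt{1+|w|^2-|\phi(w)|^2}.$$
For $z=z(w)$ and $z'=z(w')$, the left-hand side of \eqref{eq:local} equals
$$|w-w'|^2-|\phi(w)-\phi(w')|^2-(h(w)-h(w'))^2 .$$
The Lipschitz constant of $h$ on the ball of radius $\varepsilon$ is $O(\varepsilon)$. For small $\varepsilon$, this expression is thus at least $\frac12(1-\ell^2)|w-w'|^2$, and the lemma follows.
\end{proof}

\subsection{Global structure}

\begin{proposition}\label{prop:global}
The map $\pi\circ f:\U\to\RR^p$ is a homeomorphism, and $\rho$ is discrete and faithful. The set $\Sigma:=f(\U)$ satisfies the first two assumptions of Lemma~\ref{lem:smooth}, and $\rho(\widehat\Gamma)$ acts properly discontinuously and cocompactly on it.
\end{proposition}

\begin{proof}
For every $v\in V$ we have $|\pi(v)|^2\geq\ip{v}{v}$. By Lemma~\ref{lem:local}, it follows that locally
$$|\pi f(z)-\pi f(z')|\geq\sqrt c\;d(z,z').$$
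So $\pi\circ f$ is locally injective, and hence a local homeomorphism by invariance of domain. Its local inverses are $c^{-1/2}$-Lipschitz. Any partial lift of a segment of $\RR^p$ therefore has bounded length, and extends because $\U$ is complete. A local homeomorphism to $\RR^p$ along which all segments lift is a covering map. Since $\U$ is connected, $\pi\circ f$ is a homeomorphism.

Thus $f$ is an equivariant homeomorphism from $\U$ onto $\Sigma$. The action of $\widehat\Gamma$ on $\U$ is faithful and properly discontinuous, so $\rho$ is faithful and discrete. Finally, the left-hand side of \eqref{eq:local} equals $-2-2\ip{f(z)}{f(z')}$, so $\ip{f(z)}{f(z')}\leq-1$ locally.
\end{proof}

\begin{corollary}\label{cor:facets}
For distinct $F,F'\in\mathcal F$, the following are equivalent: the facets meet; their walls meet; $\ip{n_F}{n_{F'}}=0$. If these conditions fail, then no nontrivial element of $\Lambda_D$ preserves both $F$ and $F'$.
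\end{corollary}

\begin{proof}
The first condition implies the second, which implies the third by Lemma~\ref{lem:congruence}. If the third holds, then $\rho(s_F)$ and $\rho(s_{F'})$ commute. Since $\rho$ is faithful, $s_F$ and $s_{F'}$ commute in $R$, and so the facets meet.

Suppose the walls are disjoint. Then the plane spanned by $\nu_F$ and $\nu_{F'}$ is not positive definite. It is nondegenerate, since it is defined over $K$ and $W_K$ is anisotropic. So it contains a point of $\HH^p$. An element of $\Lambda_D$ preserving both facets fixes both normals, hence this point, and is trivial because $\Lambda$ is discrete and torsion-free.
\end{proof}

\subsection{Abelian subgroups}

\begin{proposition}\label{prop:rank}
Every subgroup of $\widehat\Gamma$ isomorphic to $\ZZ^j$ satisfies $j\leq\kappa$.
\end{proposition}

\begin{proof}
Let $Y$ be the Davis complex of $R$ (see \cite{dav}). It is a CAT(0) cube complex with vertex set $R$, whose cubes correspond to sets of pairwise intersecting facets. By Lemma~\ref{lem:congruence}, it has dimension at most $\kappa$. The group $\widehat\Gamma$ acts on $Y$, and the vertex stabilizers are the conjugates of $\Lambda_D$.

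Since $Y$ has finitely many shapes of cells, all elements are semisimple and their translation lengths form a discrete set \cite{bri}. Let $Z\simeq\ZZ^j$ be a subgroup of $\widehat\Gamma$. By \cite[Th.\,II.7.20]{bh}, it acts by translations on a flat of $Y$, which has dimension at most $\kappa$. If no nontrivial element of $Z$ is elliptic, then $Z$ is a discrete group of translations of this flat, and $j\leq\kappa$.

Otherwise, some nontrivial $\lambda\in Z$ fixes a vertex. After conjugating, we may assume that $\lambda\in\Lambda_D$. If $\lambda$ fixes a vertex $r\in R$, then it permutes the finitely many generators which appear in the reduced words for $r$. So some nontrivial power of $\lambda$ preserves each of the corresponding facets. By Corollary~\ref{cor:facets} these facets pairwise meet, and so $r$ has word length at most $\kappa$.

The vertices fixed by $\lambda$ thus form a nonempty, bounded, $Z$-invariant set. It follows that $Z$ fixes a point of $Y$, and that a finite-index subgroup of $Z$ fixes a vertex. This subgroup is conjugate into the uniform lattice $\Lambda$, so it is cyclic, and $j\leq 1\leq\kappa$.
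\end{proof}

\section{Proof of Theorem~\ref{thm:general}}\label{sec:proof}

Let $(n_a)_{a\in A}$ be an open tilted system, with ideal point $\xi$, and fix an integer $N\geq\max(2,q)$.

\subsection{Step 1: add isolated mirrors}

The conditions $\ip{\cdot}{\nu_a}<0$, for $a\in A$, define a neighborhood of $\xi$ in $\HH^p\cup\partial\HH^p$. Inside this neighborhood, choose $N$ small half-spaces $\{\ip{\cdot}{\nu_b}\geq0\}$, indexed by a set $A'$, whose closures are pairwise disjoint. Since $W_K$ is dense in $W$, we may take $\nu_b\in W_K$.

Choose small nonzero vectors $\tau_b\in E$, for $b\in A'$, which span $E$, and set $n_b:=\nu_b+\tau_b$. Each new hyperplane $H_b$ is ultraparallel to all the other hyperplanes, and the new half-spaces miss the points $x_a$. So $(n_a)_{a\in A\sqcup A'}$ is a tilted system, with the same value of $\kappa$.

We apply Sections \ref{sec:walls} and~\ref{sec:graph} to this larger system, and obtain a discrete and faithful representation $\rho:\widehat\Gamma\to\OO(V)$.

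\subsection{Step 2: Zariski density}

Let $\mathfrak h\subset\so(V)$ be the Lie algebra of the Zariski closure of $\rho(\widehat\Gamma)$. We identify $\so(V)$ with $\bigwedge^2V$ in the usual way.

\begin{lemma}\label{lem:dense}
The Zariski closure of $\Lambda_D$ contains $\SO(W)$, and $\mathfrak h=\so(V)$.
\end{lemma}

\begin{proof}
Let $b\in A'$. By Lemma~\ref{lem:congruence}.\eqref{it:meet}, the wall $H_b$ meets no other wall, so the whole of $H_b$ is a facet of $D$. The stabilizer of $\nu_b$ in $\Lambda$ preserves this facet and each of its sides, so it lies in $\Lambda_D$.

This stabilizer is a uniform lattice of $\SO_0(W\cap\nu_b^\perp)\simeq\SO_0(p-1,1)$, because $W_K\cap\nu_b^\perp$ is admissible. Since $p\geq3$, it is Zariski-dense in that group by the Borel density theorem \cite{bor}. The subalgebra $\so(W\cap\nu_b^\perp)$ of $\so(W)$ is maximal, since it acts irreducibly on the quotient. Two elements of $A'$ give two distinct such subalgebras. This proves the first statement, and shows that $\mathfrak h\supset\so(W)$.

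Now take a nonzero vector $x\in W\cap\nu_b^\perp$. The reflection $r_b$ normalizes $\mathfrak h$ and fixes $x$, so $\mathfrak h$ contains
$$x\wedge r_b\nu_b=x\wedge\nu_b-2\,\frac{\ip{\nu_b}{\nu_b}}{\ip{n_b}{n_b}}\;x\wedge(\nu_b+\tau_b).$$
Hence $x\wedge\tau_b\in\mathfrak h$. As $\so(W)$ acts irreducibly on $W$, we get $W\wedge\tau_b\subset\mathfrak h$. The $\tau_b$ span $E$, so $W\wedge E\subset\mathfrak h$. For a unit vector $x\in W$, the bracket of $x\wedge\tau$ and $x\wedge\tau'$ is $\pm\tau\wedge\tau'$. Thus $\mathfrak h$ also contains $\so(E)$, and $\mathfrak h=\so(V)$.
\end{proof}

\subsection{Step 3: conclusion}

The group $\widehat\Gamma$ is finitely generated, since it acts properly and cocompactly on $\U$. By Selberg's lemma, it has a torsion-free normal subgroup $\Gamma$ of finite index with $\rho(\Gamma)\subset\SO_0(p,q+1)$. The group $\rho(\Gamma)$ is Zariski-dense in $\SO(p,q+1)$ by Lemma~\ref{lem:dense}. It is spacelike cocompact by Proposition~\ref{prop:global} and Lemma~\ref{lem:smooth}, and it contains no $\ZZ^{\kappa+1}$ by Proposition~\ref{prop:rank}.

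For $a\in A$ we have $r_a=\rho(s_{F_a})$. The elements $s_{F_a}$ generate a standard subgroup of $R$. By Corollary~\ref{cor:facets}, it is the right-angled Coxeter group described in the statement. Its intersection with $\Gamma$ has finite index in it. This completes the proof of Theorem~\ref{thm:general}. \qed

\subsection{Deformations}

For $\mathbf t=(t_b)\in(0,1]^{A'}$, replace each $\tau_b$, for $b\in A'$, by $t_b\tau_b$. This gives another tilted system, with the same walls. It therefore gives a representation $\rho_{\mathbf t}$ of the same group $\widehat\Gamma$, which depends continuously on $\mathbf t$ and has all the properties established above.

\begin{lemma}\label{lem:family}
The $N$-parameter family $(\rho_{\mathbf t}|_\Gamma)$ consists of representations which are pairwise nonconjugate in $\PO(p,q+1)$.
\end{lemma}

\begin{proof}
Suppose that $g\in\OO(V)$ conjugates $\rho_{\mathbf t}|_\Gamma$ to $\rho_{\mathbf t'}|_\Gamma$, up to sign. Since $\Gamma$ is normal in $\widehat\Gamma$ and its images have trivial centralizer in $\PO(p,q+1)$, the element $g$ conjugates $\rho_{\mathbf t}$ to $\rho_{\mathbf t'}$ on all of $\widehat\Gamma$, up to sign.

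In particular, $g$ commutes with a finite-index subgroup of $\Lambda_D$, hence with $\SO(W)$ by Lemma~\ref{lem:dense}. So $g$ acts on $W$ by $\pm1$ and preserves $E$. It also maps the line through $\nu_b+t_b\tau_b$ to the line through $\nu_b+t'_b\tau_b$. Comparing the norms of the components in $E$ gives $t_b=t_b'$.
\end{proof}

\section{Applications: products of reflection groups}\label{sec:applic}

Throughout this section, $K=\QQ(\sqrt5)$ and $\varphi=(1+\sqrt5)/2$.

\subsection{Segments and pentagons}

We use two right-angled hyperbolic polytopes. Each is described by the Gram matrix of its outward unit normals $n_a$.
\begin{itemize}
\item The \emph{segment} has two normals, with scalar product $-\varphi$. The Gram matrix has signature $(1,1)$, and its Galois conjugate is positive definite. The reflection group is infinite dihedral, and contains a boost with finite index.
\item The regular right-angled \emph{pentagon} has five normals, with scalar product $0$ for adjacent sides and $-\varphi$ for nonadjacent sides. The Gram matrix is circulant, with eigenvalues $-\sqrt5$, $0$, $0$, $2+\varphi$, $2+\varphi$. Its Galois conjugate is positive semidefinite of rank $3$. The reflection group contains a surface group with finite index.
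\end{itemize}
In both cases the normals span an admissible quadratic space over $K$.

Let $u$ be a positive rational multiple of $\sum_a n_a$. It is timelike, and $\ip{u}{n_a}<0$ for all $a$. The number $\eta:=-\ip{n_a}{u}^2/\ip{u}{u}$ does not depend on $a$. It equals $(\varphi-1)/2$ for the segment and $1/\sqrt5$ for the pentagon.

\begin{proposition}\label{prop:product}
Consider $k\geq 1$ polytopes, of which $s\leq3$ are pentagons and the others are segments. Let $d=k+s$ be the sum of their dimensions. If $p>d$ and $q\geq k-1$, then $\RR^{p,q+1}$ contains an open tilted system whose reflection group is the product of the $k$ reflection groups, acting block-diagonally.
\end{proposition}

\begin{proof}
Let $V_i$ be the Lorentzian space of the $i$-th polytope, and let $u_i\in V_i$ and $\eta_i$ be as above. Set
$$V:=V_1\oplus\dots\oplus V_k\oplus\RR^{p-d}\oplus\RR^{0,q+1-k},\qquad c:=u_1+\dots+u_k,$$
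$$W:=\RR c\oplus\bigoplus_{i=1}^k\,(V_i\cap u_i^\perp)\oplus\RR^{p-d}.$$
Then $V$ has signature $(p,q+1)$ and $W$ has signature $(p,1)$. With the standard $K$-structure on $\RR^{p-d}$, the space $W$ is defined over $K$ and admissible. We take $\HH^p$ to be the sheet meeting the ray through $c$.

The numbers $\lambda_i:=\ip{u_i}{u_i}/\ip{c}{c}$ are positive and sum to $1$. We have $s\leq3$ and $(\sqrt5-1)/4<1/3$. So, after rescaling the $u_i$ by positive rationals, we may assume that
\begin{equation}\label{eq:weight}
\lambda_i>\frac{\sqrt5-1}{4}\qquad\text{for every pentagon.}
\end{equation}

Let $(n_a)$ be the family of the normals of all $k$ polytopes. Condition \ref{T1} is clear. Write a normal of the $i$-th polytope as $n_a=y_a+\alpha_au_i$, with $y_a\in V_i\cap u_i^\perp$. Its orthogonal projection to $W$ is $\nu_a=y_a+\alpha_a\lambda_ic$, which lies in $W_K$. For two normals of the $i$-th polytope, possibly equal, we get
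$$\ip{\nu_a}{\nu_b}=\ip{n_a}{n_b}+(1-\lambda_i)\,\eta_i .$$

Normals of different polytopes are orthogonal, and so are normals of adjacent sides of a pentagon. For the remaining pairs we have $\ip{n_a}{n_b}=-\varphi$, and \ref{T2} holds as soon as
$$\varphi-(1-\lambda_i)\eta_i>1+(1-\lambda_i)\eta_i .$$
For a segment this inequality says that $\lambda_i>0$. For a pentagon it is \eqref{eq:weight}.

To check \ref{T3}, let $n_a$ belong to the $i$-th polytope. Choose $y\in V_i\cap u_i^\perp$ such that $u_i+y$ represents a point in the relative interior of the corresponding facet. The vector $c+y\in W$ is timelike and future-pointing. It is orthogonal to $n_a$ and has negative scalar product with every other normal. So it can be rescaled to the required point $x_a$.

Finally, let $e$ be a unit vector of $\RR^{p-d}$. The vector $\xi:=c+\sqrt{-\ip{c}{c}}\;e$ is isotropic, and $\ip{\xi}{\nu_a}=\ip{c}{n_a}<0$ for all $a$. Thus the system is open.
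\end{proof}

\subsection{Proof of Theorem~\ref{thm:abelian}}

Apply Proposition~\ref{prop:product} to $k$ segments. This is possible because $p>k$ and $q\geq k-1$. The reflection group contains with finite index an $\RR$-diagonalizable group $\ZZ^k$, generated by one boost in each $V_i$. A family of pairwise orthogonal normals contains at most one normal of each segment, so $\kappa=k$. Theorem~\ref{thm:general} gives the result. \qed

\subsection{Proof of Theorem~\ref{thm:products}}

For \eqref{it:surf}, we may assume $s+j\geq1$. Apply Proposition~\ref{prop:product} to $s$ pentagons and $j$ segments, and then apply Theorem~\ref{thm:general}. A finite-index subgroup of a direct product contains a product of finite-index subgroups of the factors, which gives the result.

For \eqref{it:free}, let $W_K:=Kc\oplus K^p$ be the orthogonal sum of a line and of the standard form on $K^p$. Here $\ip{c}{c}=-\eta$, where $\eta$ is a small positive rational multiple of $\sqrt5$. This space is admissible. Choose a rational number $\varepsilon>0$ with $\eta<\varepsilon^2<4\eta$, and orthonormal vectors $e_1,f_1,\dots,e_k,f_k$ in $K^p$. Set
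$$\nu_{i,0}:=c-e_i,\qquad\nu_{i,\pm}:=c+e_i\pm\varepsilon f_i .$$

Write $\tau\cdot\tau':=-\ip{\tau}{\tau'}$ for the Euclidean product on $E$. Let $h_1,\dots,h_k\in E$ be the vertices of a centered regular simplex, scaled so that $h_i\cdot h_i=(k-1)\eta$ and $h_i\cdot h_{i'}=-\eta$ for $i\neq i'$. They span a subspace of dimension $k-1$. Since $q\geq2k-1$, there are pairwise orthogonal vectors $g_1,\dots,g_k\in E$, orthogonal to all the $h_i$, with $g_i\cdot g_i=1-\varepsilon^2-k\eta$. Set
$$n_{i,0}:=\nu_{i,0}+h_i,\qquad n_{i,\pm}:=\nu_{i,\pm}+h_i+g_i .$$

Vectors with different indices $i$ are orthogonal, and
$$\ip{n_{i,+}}{n_{i,-}}=0,\qquad\ip{n_{i,\pm}}{n_{i,\pm}}=2\varepsilon^2,\qquad\ip{n_{i,0}}{n_{i,0}}=1-k\eta .$$
This gives \ref{T1}. For the remaining pairs,
$$\ip{\nu_{i,0}}{\nu_{i,\pm}}^2-\ip{\nu_{i,0}}{\nu_{i,0}}\ip{\nu_{i,\pm}}{\nu_{i,\pm}}=4\eta-(1-\eta)\varepsilon^2>0,$$
which gives \ref{T2}. Condition \ref{T3} is witnessed by the timelike vectors
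$$c-\eta e_i\qquad\text{and}\qquad c+\tfrac{\eta}{2}e_i\pm\tfrac{\eta}{2\varepsilon}f_i .$$
Since $p>2k$, there is a unit vector $e\in\RR^p$ orthogonal to all the $e_i$ and $f_i$. The vector $\xi:=c+\sqrt\eta\,e$ shows that the system is open.

By Theorem~\ref{thm:general}, the reflections generate the product of $k$ copies of $(\ZZ/2\ZZ)^2*\ZZ/2\ZZ$. Each factor contains a nonabelian free subgroup of finite index, and the result follows. \qed

\subsection{Proof of Corollary~\ref{cor:teich}}

We may assume $N\geq\max(2,q)$. Apply the construction of Section~\ref{sec:proof}, with this value of $N$, to the tilted system of two segments. Let $M:=\Gamma\backslash\U$. It is a closed aspherical $p$-manifold by Proposition~\ref{prop:global}, so $\Gamma=\pi_1(M)$ has cohomological dimension $p$.

The Zariski closure of a nilpotent normal subgroup of $\rho(\Gamma)$ is a nilpotent normal subgroup of $\SO(p,q+1)$, hence is finite. By Lemma~\ref{lem:smooth}, the group $\rho(\Gamma)$ preserves a non-degenerate non-positive $(p-1)$-sphere. So Fact~\ref{fact:bk} applies, and the connected component $\mathcal T$ of $\rho|_\Gamma$ consists of discrete and faithful representations.

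None of them is Anosov, because $\Gamma$ contains $\ZZ^2$ and so is not Gromov hyperbolic. Finally, $\mathcal T$ contains the connected family $(\rho_{\mathbf t}|_\Gamma)$. Its members are Zariski-dense by Lemma~\ref{lem:dense} and pairwise nonconjugate by Lemma~\ref{lem:family}. \qed

\end{document}
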